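# A Short Proof of the Logarithmic Bound for Node-weighted Prize-Collecting Steiner Forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bateni, Hajiaghayi, and Liaghat [3] consider the node-weighted prize-collecting Steiner forest problem (PCSF) with $h$ demands. By growing dual disks around the terminals, they find a solution that costs at most $2H_{2h}$ times the fractional optimum, where $H_k=1+\frac12+\dots+\frac1k$.

We prove the same guarantee by an induction with two cases. Either one vertex joins several components at a low price, and we buy it, or we subtract a common amount from the costs of all vertices adjacent to the components. The proof uses no dual program, disks, spiders, or shortest paths. Its only graph-theoretic ingredient is a count of degrees in a forest.

Changing one parameter in the proof lowers the ratio to $\ln h+O(\log\log h)$. The leading constant is then best possible unless $\mathrm P=\mathrm{NP}$.

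## 1 Introduction

In many networks the main expense is the equipment installed at the nodes, and some customers are cheaper to compensate than to connect. The *prize-collecting Steiner forest* problem (PCSF) models both features. We are given a graph with costs on its vertices and $h$ pairs of vertices, called *demands*, each with a penalty. We choose a set of vertices and pay its cost, together with the penalty of every demand that it fails to connect. With prohibitive penalties this is the *Steiner forest* problem. If in addition all demands share an endpoint, it is the *Steiner tree* problem.

Klein and Ravi [14] obtained the first logarithmic ratio for the last two problems by repeatedly buying *spiders*, that is, subdivided stars. Guha and Khuller [10] lowered the ratio for trees from about $2\ln h$ to $(1.35+\epsilon)\ln h$. For PCSF, the first main result of Bateni et al. [3, Theorem 2] is a deterministic combinatorial algorithm with ratio $2H_{2h}$ against a linear-programming (LP) relaxation. This is the guarantee that we reprove, using a different algorithm. We do not treat the budgeted problems of [3].

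### 1.1 Contributions and Techniques

*A short proof for PCSF.* The earlier proofs known to us all grow regions around the terminals and study how these regions meet.

- Bateni et al. [3] restrict a set-indexed dual program and define disks by a growth process. They then classify the events that stop the growth and convert dual loads into distances.
- One can instead round the penalty variables of the LP and apply a bound for spiders relative to the LP, due to Guha et al. [11] for trees and Chekuri et al. [5] for forests. That bound is again proved by growing duals.
- Koutsoutis et al. [16] recently gave a simple randomized rounding scheme. Its offline analysis, presented for trees, charges shortest paths to balls at logarithmically many scales and yields a larger constant.

Our proof of Theorem 1 looks only at immediate neighbors. Suppose that $k$ components still have an unserved demand. Adding one LP constraint per component gives a total of at least $k$, in which a vertex adjacent to $d\ge1$ components is counted $d$ times. We split this coefficient as $(d-1)+1$. If the first parts supply half of the total, some single vertex merges components at a good price. Otherwise the rest supplies half. But with each vertex counted only once, any solution can be pruned to weight less than $3k$, so a local-ratio step applies. The price of this approach is the pruning step, which [3] avoids. Here it amounts to deleting leaves of a forest.

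The two steps are individually familiar. The harmonic accounting is that of greedy set cover, as used in [14, 3], and the notion of a core is adapted from [3]. Bar-Yehuda [2] applied local ratio to edge-weighted Steiner forest. Gutner [12] extended this to penalties, and our count $3k-4$ is the analogue of his ratio $3-4/n$. The degree count goes back to [1, 9], with node-weighted versions in [7, 6]. Treating shared vertices as a covering problem and the remainder as an edge-weighted problem is the idea behind [13, 4, 16], where it is applied to balls. The closest of these is [16], which also tests whether the shared vertices carry half of the LP mass. Our contribution is to make this split on neighborhoods, where it is a single inequality and no distances are needed.

*The optimal leading constant.* The total need not be split into equal halves. An uneven split gives the ratio $H_{2h}+3\ln H_{2h}+3$ by the same induction (Theorem 2). To our knowledge, no leading constant below that of [10] was known, even for Steiner tree.

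### 1.2 Organization

Section 2 proves the $2H_{2h}$ bound, and Section 3 improves the constant. Appendix A checks that our bounds also hold against the relaxation used in [3]. Appendix B shows that Theorem 1 needs no LP solver.

## 2 The Prize-Collecting Steiner Forest Problem

The graph and the demands stay fixed throughout. The algorithm only lowers costs and penalties, until a solution of cost zero appears.

### 2.1 Preliminaries

Let $G=(V,E)$ have vertex costs $c(v)\ge0$. Let $\mathcal L$ be the set of $h$ demands, where demand $i$ has endpoints $s_i,t_i$ and penalty $\pi_i\ge0$. The endpoints are called *terminals*. As in [3], we assume that terminals cost zero, which is arranged by moving each endpoint to a new pendant vertex of cost zero.

We regard paying a penalty as buying the demand. Thus the *items* are the elements of $I=V\cup\mathcal L$, and $c(i)=\pi_i$ for $i\in\mathcal L$. For a vector $f$ on $I$ and a set $X\subseteq I$, write $f(X)=\sum_{e\in X}f(e)$, and write $G[X]$ for $G[X\cap V]$. The set $X$ *serves* demand $i$ if $i\in X$ or if $s_i$ and $t_i$ are connected in $G[X]$. A *solution* is a set that serves every demand. PCSF asks for a solution minimizing $c(X)$.

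A set $S\subseteq V$ *separates* $i$ if it contains exactly one of $s_i,t_i$. Let $\delta(S)$ be the set of neighbors of $S$ in $V\setminus S$. A path leaving $S$ meets $\delta(S)$, so the following program relaxes PCSF:

$$
\mathrm{OPT}(c)=\min\bigl\{\,c\cdot x \;:\; x\in\mathbb R^I_{\ge0},\ \ x(\delta(S))+x(i)\ge1 \text{ whenever } S \text{ separates } i\,\bigr\}.
$$

Its feasible region does not depend on $c$. Its value can be computed in polynomial time, since violated constraints are found by minimum vertex cuts.

*Cores and weights.* Given $c$, let $Z$ be the set of items of cost zero. A demand is *open* if $Z$ does not serve it. A *core* is a component of $G[Z]$ containing an endpoint of an open demand. Let $k\le2h$ be the number of cores. The endpoints of an open demand lie in two different cores. Hence either $k=0$ and $Z$ is a solution, or $k\ge2$.

Let $d(v)$ be the number of cores $C$ with $v\in\delta(C)$. Let each core *mark* one arbitrary open demand that it separates. Define weights on the items by

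$$
w(v)=\min\{1,d(v)\}\quad(v\in V),\qquad w(i)=\text{the number of marks on } i\quad(i\in\mathcal L).
$$

Then $w$ vanishes on $Z$, and $w(\mathcal L)=k$. For each core, take the LP constraint of that core and its marked demand. Adding these $k$ constraints shows that every feasible $x$ satisfies

$$
w\cdot x+\sum_{v:\,d(v)\ge2}(d(v)-1)\,x(v)\ \ge\ k. \tag{1}
$$

Only items of positive cost have a nonzero coefficient in (1). In particular, $\mathrm{OPT}(c)>0$ whenever $k>0$.

**Lemma 1.** *Let $k\ge2$. Given a solution $X$, one can find in polynomial time a solution $X'\subseteq X\cup Z$ with $w(X')\le3k-4$.*

*Proof.* In $G[X\cup Z]$, contract each core to one node. For every vertex of weight one in this graph, select one edge joining it to a core. The selected edges form disjoint stars, so they extend to a maximal spanning forest. From this forest, repeatedly delete non-core nodes of degree at most one. In the resulting forest $F$, two cores share a tree exactly when they are connected in $G[X\cup Z]$.

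Let $X'$ consist of $Z$, the non-core vertices of $F$, and the open demands whose endpoints lie in different trees of $F$. Then $X'$ is a solution. The demands just added are not connected in $G[X]$, so they belong to $X$. Hence $X'\subseteq X\cup Z$.

Suppose that $F$ has $p$ trees and $r$ non-core nodes. Its degrees sum to $2(k+r-p)$, and the non-core nodes contribute at least $2r$. So the degrees of the cores sum to at most $2k-2p$. Every surviving vertex of weight one still has its selected edge to a core, and therefore $w(X'\cap V)\le2k-2p$.

If $p=1$, then $X'$ contains no open demand, and $w(X')\le2k-2\le3k-4$. If $p\ge2$, then $w(X')\le2k-4+w(\mathcal L)=3k-4$. ∎

### 2.2 An algorithm for the PCSF problem

The algorithm carries a number $B$, intended as an upper bound on $\mathrm{OPT}(c)$. It buys a vertex if the price per eliminated core is at most $2B/k$. If no vertex is that cheap, it subtracts a multiple of $w$ from the costs. We write $c[v\to0]$ for $c$ with the cost of $v$ set to zero.

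> **Algorithm 1.** $\mathrm{Solve}(c,B)$
>
> 1. Compute $Z$, $k$, $d$ and $w$ from $c$. If $k=0$, return $Z$.
> 2. *(Buy.)* If some vertex $v$ has $d(v)\ge2$ and $c(v)\le\frac{2B}{k}(d(v)-1)$, return $\mathrm{Solve}(c[v\to0],B)$.
> 3. *(Discount.)* Otherwise, let $\epsilon$ be the largest number with $c-\epsilon w\ge0$. Compute $X=\mathrm{Solve}(c-\epsilon w,\ B-\epsilon k/2)$. Return the set $X'$ of Lemma 1, taken with respect to $Z$ and $w$ from Line 1.

Each recursive call enlarges $Z$, so there are at most $|I|$ of them. Since $w$ takes values in $\{0,1,2\}$, each call at most doubles the common denominator of the costs. Thus for every rational $B$ the algorithm returns a solution in polynomial time.

**Theorem 1.** *Algorithm 1, called with $B=\mathrm{OPT}(c)$, returns a solution of cost at most $2H_{2h}\cdot\mathrm{OPT}(c)$.*

*Proof.* For all positive integers $k$ and $m$,

$$
H_k\ \ge\ H_m+\frac{k-m}{k}, \tag{2}
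$$

because $1/j\ge1/k$ for $j\le k$ and $1/j<1/k$ for $j>k$. Since there are at most $2h$ cores, it suffices to prove the following.

**Claim.** *If $c$ has $k$ cores and $B\ge\mathrm{OPT}(c)$, then the output of $\mathrm{Solve}(c,B)$ costs at most $2H_kB$.*

We use induction on the number of items of positive cost. If $k=0$, the output costs $0$, and we take $H_0=0$. So let $k\ge2$, which implies $B>0$. Let $X$ be the output of the recursive call. Enlarging $Z$ opens no demand, so every core of that call contains a current core. In particular, that call has at most $k$ cores.

- *Buy.* Lowering a cost does not increase $\mathrm{OPT}$, so the induction hypothesis applies. The $d(v)$ cores adjacent to $v$ now lie in one component, so at most $m=k-d(v)+1\ge1$ cores remain. By (2),
$$
c(X)\ \le\ 2H_mB+c(v)\ \le\ 2B\Bigl(H_m+\frac{k-m}{k}\Bigr)\ \le\ 2H_kB.
$$

- *Discount.* Let $c'=c-\epsilon w$, and let $x$ be an optimal fractional solution for $c$. No vertex passed the test in Line 2, so
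$$
\sum_{v:\,d(v)\ge2}(d(v)-1)\,x(v)\ \le\ \frac{k}{2B}\,c\cdot x\ \le\ \frac k2 .
$$
By (1), $w\cdot x\ge k/2$. Hence $\mathrm{OPT}(c')\le c'\cdot x\le B-\epsilon k/2$, and the induction hypothesis applies. Since $X'\subseteq X\cup Z$ and $c'$ vanishes on $Z$, we have $c'(X')\le c'(X)$. Lemma 1 now gives
$$
c(X')\ =\ c'(X')+\epsilon\,w(X')\ \le\ 2H_k\Bigl(B-\frac{\epsilon k}{2}\Bigr)+\epsilon(3k-4)\ \le\ 2H_kB.
$$
The last step uses $kH_k\ge3k-4$, which follows from (2) with $m=4$, since $H_4>2$. ∎

## 3 The Optimal Leading Constant

For large $k$, the inequality $kH_k\ge3k-4$ leaves much room in the Discount case. We spend this room on a stricter test for buying. For $k\ge1$, put

$$
\lambda_k=1+\frac{3}{H_k},\qquad \alpha_k=H_k+3\ln H_k+3,
$$

and let $\alpha_0=0$. The sequence $\alpha_k$ is increasing.

**Theorem 2.** *A solution to PCSF of cost at most $(H_{2h}+3\ln H_{2h}+3)\cdot\mathrm{OPT}(c)$ can be found in deterministic polynomial time.*

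*Proof.* In Line 2, replace $2B/k$ by $\lambda_kB/k$. In Line 3, replace $B-\epsilon k/2$ by $B'=B-3\epsilon k/(H_k+3)$. We repeat the induction of Theorem 1 with $\alpha_k$ in place of $2H_k$.

- *Buy.* Let $m=k-d(v)+1$. From $\ln(H_k/H_m)\ge1-H_m/H_k$ and (2), we get
$$
\alpha_k-\alpha_m\ \ge\ \lambda_k(H_k-H_m)\ \ge\ \lambda_k\,\frac{k-m}{k}.
$$
Thus $c(X)\le\alpha_mB+c(v)\le\alpha_kB$.

- *Discount.* The sum in (1) is now at most $k/\lambda_k$, so $w\cdot x\ge k-k/\lambda_k=3k/(H_k+3)$. Hence $\mathrm{OPT}(c')\le B'$. Since $\alpha_k\ge H_k+3$, we obtain $c(X')\le\alpha_kB'+3\epsilon k\le\alpha_kB$. ∎

A set cover instance with $h$ elements is a node-weighted Steiner tree instance with $h$ demands [14]. For every fixed $\eta>0$, approximating set cover within $(1-\eta)\ln h$ is NP-hard [8]. So the leading constant in Theorem 2 cannot be improved unless $\mathrm P=\mathrm{NP}$.

## Appendix A. Comparison of the Relaxations

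The relaxation in [3], like the one for trees in [15], indexes its penalty variables by vertex sets. Let $\mathcal S_i$ be the family of sets separating demand $i$. Over $x,z\ge0$, that program minimizes

$$
\sum_{v\in V}c(v)x(v)+\frac12\sum_{i\in\mathcal L}\pi_i\sum_{R\in\mathcal S_i}z(R)
$$

subject to $x(\delta(S))+\sum_{R\in\mathcal S_i:\,R\supseteq S}z(R)\ge1$ for all $i$ and all $S\in\mathcal S_i$. We show that its value is at least $\mathrm{OPT}(c)$, so both theorems hold against it as well.

Take a feasible pair $(x,z)$. Since terminals cost zero, we may assume $x\ge1$ on them. Let $a_i$ be the total $z$-value of the sets in $\mathcal S_i$ containing $s_i$, and let $b_i$ be that of the sets in $\mathcal S_i$ containing $t_i$. Put $x(i)=(a_i+b_i)/2$. Then $c\cdot x$ equals the objective above.

To check feasibility, let $S$ separate $i$, say with $s_i\in S$. If $t_i\in\delta(S)$, then $x(\delta(S))\ge1$. Otherwise $S'=V\setminus(S\cup\delta(S))$ contains $t_i$ but not $s_i$, and $\delta(S')\subseteq\delta(S)$. The constraints for $S$ and $S'$ give $x(\delta(S))+a_i\ge1$ and $x(\delta(S))+b_i\ge1$. Their average is $x(\delta(S))+x(i)\ge1$.

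## Appendix B. Avoiding the LP Solver

Theorem 1 solves the LP only to obtain the initial number $B$. Bisection can replace this step with no loss in the ratio, which makes the algorithm combinatorial.

Scale the costs to integers. Put $\alpha=2H_{2h}$ and $q=|I|!\,(2h)!$. The LP has $|I|$ variables and $0/1$ constraints, so by Cramer's rule $\mathrm{OPT}(c)$ has denominator at most $|I|!$. Hence $\alpha\,\mathrm{OPT}(c)$ has denominator at most $q$.

Call $B$ *good* if the output of $\mathrm{Solve}(c,B)$ costs at most $\alpha B$. By the Claim, every $B\ge\mathrm{OPT}(c)$ is good. Start with $[a,b]=[0,c(I)]$. Repeatedly replace $b$ by the midpoint if the midpoint is good, and replace $a$ by it otherwise. Throughout, $a\le\mathrm{OPT}(c)$ and $b$ is good.

After polynomially many steps, $b-a<1/(\alpha q)$. The cost of the output of $\mathrm{Solve}(c,b)$ is then an integer smaller than $\alpha\,\mathrm{OPT}(c)+1/q$, and so it is at most $\alpha\,\mathrm{OPT}(c)$.
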